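\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC1}{Theorem C.1}
\newtheorem*{thmC2}{Theorem C.2}
\newtheorem*{thmD}{Theorem D}

\def\F{\mathbb F}
\def\G{\mathbf G}
\def\cG{\mathcal G}
\def\cV{\mathcal V}
\def\g{\mathfrak g}
\def\gb{\bar{\mathfrak g}}
\def\z{\mathfrak z}
\def\e{\mathfrak e}
\def\fc{\mathfrak c}
\def\eps{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Super-approximation in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

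\begin{abstract}
We prove that the congruence quotients of a finitely generated Zariski dense subgroup of an absolutely almost simple group over a global function field form a family of expanders. The moduli are arbitrary. The result holds for all types in characteristic at least $5$, and for most types in characteristics $2$ and $3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$, let $S$ be a finite nonempty set of places of $K$, and let $R$ be the ring of $S$-integers. The reader may keep in mind $R=\F_q[t]$. For a nonzero ideal $f$ of $R$ we write $\pi_f$ for reduction modulo $f$.

Let $\Gamma<\GL_m(R)$ be generated by a finite symmetric set $\Omega$. We say that $\Gamma$ has \emph{super-approximation} if the Cayley graphs
\[
\operatorname{Cay}\bigl(\pi_f(\Gamma),\pi_f(\Omega)\bigr),\qquad f\text{ a nonzero ideal of }R,
\]
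form a family of expanders. Equivalently, if $\overline\Gamma$ is the closure of $\Gamma$ in $\GL_m(\widehat R)$, then $L^2_0(\overline\Gamma)$ has no almost $\Gamma$-invariant vectors. In particular, the property does not depend on $\Omega$.

We will consider absolutely almost simple groups $\G$ subject to the condition
\begin{equation}\label{eq:type}
\begin{split}
&\text{if $p=2$, then $\G$ is not of type $A_1$, $B_n$, $C_n$ or $F_4$;}\\
&\text{if $p=3$, then $\G$ is not of type $G_2$.}
\end{split}
\end{equation}

\subsection{Expansion modulo arbitrary ideals}

\begin{thm}\label{thm:main}
Let $\Gamma<\GL_m(R)$ be finitely generated. Suppose that the identity component of the Zariski closure of $\Gamma$ is absolutely almost simple and satisfies~\eqref{eq:type}. Then $\Gamma$ has super-approximation.
\end{thm}

For example, the theorem applies to every finitely generated Zariski dense subgroup of $\SL_m(\F_q[t])$ if $m\geq3$, or if $m=2$ and $q$ is odd.

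In characteristic zero this subject began with the work of Bourgain and Gamburd on primes and prime powers \cite{BG1,BG2}. Square-free moduli were treated by Bourgain, Gamburd and Sarnak \cite{BGS}, by Varj\'u \cite{V}, and by Salehi Golsefidy and Varj\'u \cite{SGV}, and their powers by Salehi Golsefidy \cite{SG}. Arbitrary moduli were reached by Bourgain and Varj\'u for $\SL_m(\mathbb Z)$ \cite{BV}, and by He and de Saxc\'e for simple groups \cite{HS}.

Much less was known in positive characteristic. Bradford \cite{Br} considered subgroups of $\SL_2(\F_p[t])$ and irreducible moduli whose degrees have no small prime factors. The strongest earlier result that we know of is due to Longo and Salehi Golsefidy \cite{LSG}. They treat simply connected absolutely almost simple groups over $\F_q(t)$, for $p>5$, when the traces of $\Ad\Gamma$ generate $\F_q(t)$. Their moduli are square-free, and the irreducible factors must have distinct degrees, none of which has a small prime factor. Theorem~\ref{thm:main} removes all the conditions on the modulus. We do not treat the types excluded by~\eqref{eq:type}, nor Zariski closures with several simple factors.

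\subsection{Spectral gap in compact groups}

Powers of a single prime give the following counterpart of \cite{BG2}.

\begin{cor}\label{cor:local}
Let $m\geq3$, or let $m=2$ and $q$ be odd. Let $\Gamma<\SL_m(\F_q[[t]])$ be Zariski dense and generated by finitely many matrices whose entries are algebraic over $\F_q(t)$. Then the translation action of $\Gamma$ on its closure in $\SL_m(\F_q[[t]])$ has a spectral gap.
\end{cor}

\begin{proof}
The entries generate a global field $K$ over $\F_q(t)$, and the inclusion $K\subset\F_q((t))$ defines a place of $K$. Choose $S$ to contain the poles of the entries and to omit this place. The closure in question is then a quotient of $\overline\Gamma$.
\end{proof}

\subsection{Comparison with characteristic zero}

We follow the scheme of Bourgain and Gamburd. It reduces the theorem to showing that a set which the random walk visits with probability at least $|R/f|^{-\eps}$ fills most of $\pi_f(\Gamma)$ after boundedly many multiplications.

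Two difficulties arise in positive characteristic. First, $R/f$ has many subrings. These come from subfields of residue fields, from isomorphisms between the residue fields of different primes, and from the splitting of $R/P^2\to R/P$, and each of them produces proper subgroups. Second, the successive congruence quotients are vector spaces over $\F_p$, so they have a vast number of additive subgroups which are not $R$-modules.

The second difficulty was met by Einsiedler, Lindenstrauss and Mohammadi \cite{ELM} in their work on diagonal actions. There the invariance groups of leafwise measures are additive subgroups of root groups, and there are too many of these to classify. One step of their argument is to pass to the noncommutative group that these subgroups generate, and to take its traces. By a theorem of Pink \cite{P1} the traces generate a subfield which controls the additive subgroups. We do not use their measure classification, but traces and subfields play a similar role in our proof.

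In \S\ref{sec:traces} we show that the traces of a large set of words of length $\ell$ generate a subring of $R$ of colength $O(\ell)$. This is a bound of Castelnuovo type for the arithmetic genus of a curve, which we derive from Kneser's theorem for field extensions. It deals with all the subrings above at once, and leads to the square-free case in \S\ref{sec:sqfree}. In \S\ref{sec:mult} we show that traces act as scalars on the congruence quotients, and that bounded sums of products of traces fill most of $R/f$. For this we expand in a base $y$ which is itself a polynomial in traces. Differentiation, as in the Mason--Stothers theorem, shows that $y$ is almost square-free, so the square-free case supplies the digits. This takes the place of the sum-product and equidistribution theorems used in \cite{BG2,BV,HS}. The passage through the congruence filtration in \S\ref{sec:proof} is modelled on \cite{BV,HS}.

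\section{Notation}

\subsection{}\label{sec:fields}
All degrees are taken over $\F_p$. Thus $|f|:=|R/f|=p^{\deg f}$ for an ideal $f$. For $x\in K$ we let $\deg x$ be the degree of its polar divisor $(x)_\infty$, which equals $[K:\F_p(x)]$ if $x$ is not constant. For $0\neq x\in R$ we have $\deg(xR)\leq\deg x$. The letter $P$ denotes a nonzero prime of $R$, with valuation $v_P$ and completion $R_P$. A finite set of primes is identified with its product.

If $\deg f\leq n$, then the number of divisors of $f$ is $p^{o(n)}$, and so is $\prod_{P\mid f}(C\deg P)$ for any fixed $C\geq1$. This is because there are only finitely many primes of each degree.

Let $L(D)$ be the Riemann--Roch space of an effective divisor $D$. Then $\dim_{\F_p}L(D)\leq\deg D+O(1)$. If $D$ is supported on $S$ and $\deg D-\deg f$ exceeds a constant, then $L(D)$ maps onto $R/f$. Put $R_j=L(j\sum_{v\in S}v)$.

Fix a nonzero derivation $\partial$ of $K$ with $\partial R\subset R$. Its kernel is $K^p$, and $\partial R_j\subset R_{j+O(1)}$.

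\subsection{}
We assume that $1\in\Omega$, and let $\mu$ be the uniform probability measure on $\Omega$. We write $\mu^\ell$ for its convolution powers, $H^k$ for the set of products of $k$ elements of $H$, and $\Gamma(f)=\Gamma\cap\ker\pi_f$. Norms of measures are $\ell^2$-norms, and $\tilde\nu(g)=\nu(g^{-1})$. The \emph{density} of a subset $Y$ of a finite set $X$ is $|Y|/|X|$.

Let $X\subset\Gamma$ and $j\leq L$. Some left translate of $X$ has $\mu^j$-measure at least $\mu^L(X)$. By the symmetry of $\mu$ this gives
\begin{equation}\label{eq:shorten}
\mu^{2j}(X^{-1}X)\geq\mu^L(X)^2.
\end{equation}

The letters $c,C$ denote positive constants which depend only on $\Gamma$, $\Omega$ and the data fixed in \S\ref{sec:prelim}. They may change from line to line, while $c_0,c_1,\ldots$ keep their values.

\section{Preliminary results}\label{sec:prelim}

\subsection{Strong approximation}\label{sec:SA}

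We use the following theorem of Pink, which extends work of Weisfeiler \cite{W}.

\begin{thmA}[Cf.\ {\cite[Thm.~3.6]{P1}} and {\cite[Thm.~0.2]{P2}}]
Let $\Lambda$ be a finitely generated Zariski dense subgroup of the $K$-points of an absolutely simple adjoint group satisfying~\eqref{eq:type}. Then there are a global subfield $K_0\subset K$ and a $K_0$-form $\mathbf H$ of this group, with $\Lambda\subset\mathbf H(K_0)$, such that the following holds. If $S_0$ is the finite set of places of $K_0$ at which $\Lambda$ is unbounded, then the preimage of $\Lambda$ in the simply connected cover $\widetilde{\mathbf H}(K_0)$ has open closure in $\widetilde{\mathbf H}(\mathbb A^{S_0}_{K_0})$.
\end{thmA}

Super-approximation passes from a subgroup $\Gamma_1$ of finite index to $\Gamma$, because $L^2(\overline\Gamma)$ is a finite sum of copies of $L^2(\overline{\Gamma}_1)$ as a representation of $\Gamma_1$. Apply Theorem~A to the adjoint image of the part of $\Gamma$ in the identity component. The cokernel of $\widetilde{\mathbf H}(K_0)\to\mathbf H(K_0)$ is abelian of finite exponent. Hence a subgroup $\Gamma_2$ of finite index in the preimage maps onto a subgroup $\Gamma_1$ of finite index in $\Gamma$. No prime of $R$ lies over $S_0$, so this map extends continuously to the adelic closures. It is therefore enough to treat $\Gamma_2$.

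The group $\Gamma_2$ preserves a lattice over the $S_0$-integers in a faithful representation. The schematic closure of $\widetilde{\mathbf H}$ and group smoothening \cite[\S7.1, Thm.~5]{Neron} give a smooth affine model containing $\Gamma_2$. After changing notation we may thus make the following standing assumption.

\medskip
\emph{$\cG\subset\GL_m$ is a smooth closed subgroup scheme over $R$. Its generic fiber $\G$ is simply connected and absolutely almost simple, of dimension $d$, and satisfies~\eqref{eq:type}. The group $\Gamma$ lies in $\cG(R)$, and $\overline\Gamma$ is open in $\cG(\widehat R)$.}
\medskip

Every fixed regular function on $\cG$ maps $\Omega^\ell$ into $R_{C\ell}$. If $\deg f\leq n$, then $|\cG(R/f)|=|f|^dp^{o(n)}$.

\subsection{The Lie algebra and the trace}\label{sec:lie}

Let $\g=\operatorname{Lie}\cG$, let $\z$ be its center, and put $\gb=\g/\z$. These are projective $R$-modules. Under~\eqref{eq:type}, the group $\G$ acts trivially on $\z_K$, and $\gb_K$ is absolutely irreducible and is the only simple quotient of $\g_K$; see \cite[Prop.~1.11]{P1}. Moreover, no root is divisible by $p$ in the character lattice. It follows that $\g_K$ is perfect, that $\gb_K$ has trivial center, and that
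\begin{equation}\label{eq:coinv}
\sum_{\gamma\in\Gamma}(\Ad\gamma-1)\g_K=\g_K.
\end{equation}
Let $\rho$ be the representation on $\gb$, and put $\tau=\tr\rho$. On a maximal torus $\tau$ is a constant plus the sum of the roots, so its differential is not identically zero.

If $\mathfrak b$ divides $\mathfrak a$, then by smoothness $\Gamma(\mathfrak a)/\Gamma(\mathfrak a\mathfrak b)$ embeds equivariantly in the additive group $\g\otimes\mathfrak a/\mathfrak a\mathfrak b$. We call the image of an element its \emph{class}. Commutators of elements correspond to brackets of classes.

\begin{lem}\label{lem:subfields}\leavevmode
\begin{enumerate}
\item $K$ has only finitely many subfields of any given finite index.
\item Let $K'\subset K$ have finite index. Then $\G'=\mathcal R_{K/K'}\G$ is smooth, connected and perfect, and $\Gamma$ is Zariski dense in it. If $K'\neq K$, then $a\tau(\Gamma)\not\subset K'$ for every $a\in K^\times$.
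\end{enumerate}
\end{lem}

\begin{proof}
Fix a nonconstant $t\in K$. Some coefficient $x$ of the characteristic polynomial of $t$ over $K'$ is nonconstant, and $\deg x\leq[K:K']\deg t$. This leaves finitely many possibilities for $x$. Each extension $K/\F_p(x)$ is simple, so it has finitely many intermediate fields. This proves (1).

For the first assertions in (2) see \cite[Prop.~A.5.9 and Cor.~A.7.11]{CGP}. Choose a place $w$ of $K'$ with no place of $S$ above it. The closure of $\Gamma$ in $\G'(K'_w)=\prod_{v\mid w}\G(K_v)$ is open, which gives Zariski density. Since $d\tau\neq0$, the closure of $\tau(\Gamma)$ has nonempty interior in $K\otimes_{K'}K'_w$. It is therefore not contained in the proper subspace $a^{-1}K'_w$.
\end{proof}

\subsection{Good primes}\label{sec:good}

Put $G_P=\cG(R/P)$. We fix a set of \emph{good} primes, containing all but finitely many primes, for which the following hold.

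\begin{enumerate}
\item[(G-1)] $\overline\Gamma$ is the direct product of $\prod_{P\text{ good}}\cG(R_P)$ and of its projection to the other primes. The reduction of $\cG$ at a good prime is semisimple and simply connected, and $G_P$ is quasisimple with center of bounded order.
\item[(G-2)] Every nontrivial irreducible complex representation of $G_P$ has dimension at least $|P|^{1/2}$, by \cite{LS}. Hence every proper subgroup has index at least $|P|^{1/2}$.
\item[(G-3)] $|\chi(g)|\leq C|P|^{-1/2}\chi(1)$ for every nontrivial irreducible character $\chi$ of $G_P$ and every noncentral $g$, by Gluck's theorem \cite{Gl}.
\item[(G-4)] $\tau$ takes at least $c|P|$ values on $G_P$, by the Lang--Weil estimate. The module $\gb/P\gb$ is irreducible over $\F_p[G_P]$, and $\g/P\g$ acts nontrivially on it. Also $\g/P\g$ is perfect and $\sum_{g\in G_P}(\Ad g-1)(\g/P\g)=\g/P\g$.
\end{enumerate}

We also use the following result.

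\begin{thmB}[\cite{LP}, Theorem 0.5]
The adjoint Chevalley group scheme of a given simple type has a representation $\varrho$ with the following property. Let $\mathbf H$ be its fiber over $\overline{\F}_p$ and let $\Lambda<\mathbf H(\overline\F_p)$ be finite. If every $\Lambda$-invariant subspace of $\varrho$ is $\mathbf H$-invariant, then there is a Frobenius map $F$ with $[\mathbf H^F,\mathbf H^F]\subset\Lambda\subset\mathbf H^F$.
\end{thmB}

Under~\eqref{eq:type}, $F$ is the Frobenius map of a form of $\mathbf H$ over a finite field. We include in the definition of a good prime that the image of $G_P$ satisfies the hypothesis of Theorem~B; this holds whenever $|P|$ is large, cf.\ \cite[\S3]{LP}.

\subsection{Growth in finite groups}

\begin{thmC1}[Cf.\ \cite{BG1} and {\cite[Lemma 15]{V}}]
Let $\nu$ be a symmetric probability measure on a finite group and let $\Theta\geq2$. If $\|\nu*\nu\|\geq\Theta^{-1}\|\nu\|$, then there is a symmetric set $A$ containing $1$ with
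\[
|A|\leq\Theta^C\|\nu\|^{-2},\qquad|A^3|\leq\Theta^C|A|,\qquad\nu*\nu(A)\geq\Theta^{-C},
\]
where $C$ is absolute. In particular $|A^k|\leq\Theta^{Ck}|A|$ for all $k$, after enlarging $C$.
\end{thmC1}

\begin{thmC2}[\cite{BGT,PS}]
If $P$ is good and $A$ generates $G_P$, then $|A^3|\geq c\min(|A|^{1+c},|G_P|)$.
\end{thmC2}

These have a standard consequence.

\begin{lem}\label{lem:oneprime}
For every $\kappa>0$ there is $k$ such that the following holds for all but finitely many $P$. If a probability measure $\nu$ on $G_P$ gives mass at most $2|P|^{-\kappa}$ to every coset of every proper subgroup, then $(\tilde\nu*\nu)^k$ is within $|P|^{-1}$ of the uniform measure in total variation.
\end{lem}

\begin{proof}
The powers of $\tilde\nu*\nu$ satisfy the same hypothesis. Take $\Theta=|P|^\delta$, with $\delta$ small in terms of $\kappa$. After boundedly many squarings we reach a power $\nu'$ to which Theorem~C.1 applies. The resulting set $A$ generates $G_P$ and has at least $|P|^{\kappa/2}$ elements, so $|A|\geq|G_P||P|^{-C\delta}$ by Theorem~C.2. Hence $\|\nu'\|^2\leq|P|^{1/4}/|G_P|$. By (G-2), the nontrivial eigenvalues of $\nu'$ are at most $|P|^{-1/8}$ in absolute value. A bounded power of $\nu'$ therefore has the required property.
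\end{proof}

Let $J$ be an ordered finite set of good primes and put $G_J=\prod_{P\in J}G_P$. A nonempty set $X\subset G_J$ is \emph{regular}, with degrees $(D_P)$, if for each $P$ every initial segment of an element of $X$ that stops just before $P$ has exactly $D_P$ continuations at $P$. Thus $|X|=\prod D_P$.

\begin{lem}[Cf.\ \cite{BGS}]\label{lem:regular}
Let $\deg J\leq n$.
\begin{enumerate}
\item Every nonempty $X\subset G_J$ has a regular subset with at least $|X|p^{-o(n)}$ elements.
\item If $X$ is regular and $I=\{P:D_P>|G_P||P|^{-1/6}\}$, then $X^3$ projects onto $G_I$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), sort the initial segments preceding the last coordinate by their number of continuations, in dyadic ranges. Keep the range that accounts for the most elements, and prune to a common number of continuations. Repeat with each earlier coordinate. The loss at $P$ is a factor $O(\deg P)$.

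For (2), any three subsets of $G_P$ with more than $|G_P||P|^{-1/6}$ elements have product $G_P$, by (G-2) and Gowers' theorem \cite{Go,NP}. We may thus construct the three factors one coordinate at a time, making arbitrary choices outside $I$.
\end{proof}

\subsection{Escape from subvarieties}

The next lemma is a variant of the escape estimates in \cite{SGV}. We prove it with Furstenberg's lemma \cite{Fu}.

\begin{lem}\label{lem:escape}
Let $\G'$ be as in Lemma~\ref{lem:subfields}, possibly with $K'=K$. Let $\cV$ be a $K$-space of regular functions on $\G'_K$, of finite dimension $r$ and invariant under left translations. There is $\kappa>0$ with the following properties.
\begin{enumerate}
\item If a nonzero element of $\cV$ vanishes on a subgroup $\Lambda<\Gamma$, then $\mu^\ell(\gamma\Lambda)\leq p^{-\kappa\ell}$ for all $\gamma$ and $\ell$.
\item If $1\in B=B^{-1}\subset\Gamma$ and $\mu^\ell(B)>p^{-\kappa\ell}$, then no nonzero element of $\cV$ vanishes on $B^r$.
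\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be an algebraic representation of $\G'$ over a global field $E\supset K$, with absolutely irreducible composition factors. We claim that there is no $\Gamma$-invariant mean on the set of $E$-lines in $V$ which are not fixed by $\Gamma$.

Let $V$ be a counterexample of least dimension. Since $\G'$ is perfect, a line which is not fixed remains so modulo the invariant vectors. Hence $V$ has no invariant vectors. By minimality, the lines in a proper subrepresentation have mean zero. Suppose $W\neq W'$ are irreducible subrepresentations. A line whose images in $V/W$ and $V/W'$ are fixed is itself fixed, so one of these quotients would be a smaller counterexample. Thus $V$ has a unique irreducible subrepresentation $W$, and it is nontrivial.

The image of $\Gamma$ in $\GL(W)$ is infinite and finitely generated, so it is unbounded over some completion $E_w$. The mean gives an invariant probability measure on $\mathbb P(V\otimes E_w)$. Among the subspaces of least dimension which have positive measure, choose one, $V'$, of largest measure. Its $\Gamma$-orbit is finite, so it is invariant because $\G'$ is connected. The restriction of the measure to $\mathbb P(V')$ gives no mass to proper subspaces. By Furstenberg's lemma $\Gamma$ is bounded in $\operatorname{PGL}(V')$, and hence in $\GL(V')$, as it acts with determinant one. But $V'\supset W\otimes E_w$. This contradiction proves the claim.

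It follows that $\mu$ has norm less than $1$ on $\ell^2$ of the set of lines which are not fixed. Apply this to the exterior powers of $\cV$, over a suitable finite extension of $K$. In (1), the functions in $\cV$ that vanish on $\Lambda$ form a subspace which is invariant under $\Lambda$, but not under the Zariski dense group $\Gamma$. This gives (1).

The subspaces of functions vanishing on $B^j$ decrease with $j$, and are constant once two consecutive ones agree. So a function in $\cV$ that vanishes on $B^r$ vanishes on $\langle B\rangle$, and (2) follows.
\end{proof}

Taking $\Lambda=\{1\}$, we obtain $c_0>0$ with
\begin{equation}\label{eq:kesten}
\mu^\ell(\gamma)\leq p^{-c_0\ell}\qquad\text{for all }\gamma\in\Gamma\text{ and all }\ell.
\end{equation}

\section{The ring of traces}\label{sec:traces}

Fix a finite dimensional translation invariant space $\cV_0\subset K[\G]$ that contains the constants, the matrix coefficients of $\Ad$, and the entries of the maps $\gamma\mapsto[\gamma',[\gamma,g]]$ for all $\gamma',g\in\G(K)$. We also require that it contain the matrix coefficients of $\varrho$ after an extension of scalars which splits $\G$. Put $r=\dim\cV_0$.

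Given $c_1>0$, call a set $B\subset\Omega^\ell$ \emph{thick} if $1\in B=B^{-1}$ and $\mu^\ell(B)\geq p^{-c_1\ell}$. The following is the main result of this section.

\begin{prop}\label{prop:thick}
There is $c_1>0$ such that the following hold for all large $\ell$ and all thick $B\subset\Omega^\ell$.
\begin{enumerate}
\item There are $h_1,\ldots,h_r\in B^r$ and $0\neq b\in R$ with $\deg b\leq C\ell$, such that for every $\gamma\in\Gamma$ there are $a_i\in R$ with $b\varphi(\gamma)=\sum_ia_i\varphi(h_i)$ for all $\varphi\in\cV_0$.
\item There is $x\in R\setminus K^p$ with $c\ell\leq\deg x\leq C\ell$ which is a sum of at most two products $\tau(h)\tau(h')$ with $h,h'\in B^C$.
\item There is a set of primes $\Sigma$ with $\deg\Sigma\leq C\ell$ such that $\pi_{f^2}\langle B\rangle=\cG(R/f^2)$ for every square-free $f$ prime to $\Sigma$.
\end{enumerate}
\end{prop}

We take $c_1\leq c_0/2$, and smaller than the constants of Lemma~\ref{lem:escape} for finitely many spaces $\cV$. These spaces will not depend on $c_1$.

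\begin{proof}[Proof of (1) and (2)]
Choose a basis $\varphi_1,\ldots,\varphi_r$ of $\cV_0$ in $R[\cG]$. By Lemma~\ref{lem:escape} there are $h_i\in B^r$ with $b:=\det(\varphi_j(h_i))\neq0$. Part (1) is Cramer's rule.

In particular the $\rho(h_i)$ span $\End(\gb_K)$, so $\rho(\gamma)$ is determined by the values $\tau(\gamma h_i)$. The kernel of $\rho$ on $\Gamma$ is finite, and $|B|\geq p^{c_0\ell/2}$ by~\eqref{eq:kesten}. Therefore
\begin{equation}\label{eq:manytraces}
|\tau(B^{r+1})|\geq p^{c_2\ell},
\end{equation}
where $c_2$ does not depend on $c_1$. At most $p^{Cj}$ elements of $R$ have degree at most $j$, so there is $h_0\in B^{r+1}$ with $\deg\tau(h_0)\geq c\ell$.

Let $\Delta(g)$ be the coefficient of $T^{\operatorname{rank}\G}$ in $\det(T+1-\Ad g)$, where we use the absolute rank. It is nonzero exactly at the regular semisimple elements. The functions $\Delta$, $\partial\tau$ and $\gamma\mapsto\partial(\tau(h_0)\tau(\gamma))$ are regular on $(\mathcal R_{K/K^p}\G)_K$, and they are nonzero by Lemma~\ref{lem:subfields}(2). Their product is nonzero and lies in a fixed two dimensional space. By Lemma~\ref{lem:escape} there is $h_*\in B^C$ with
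\begin{equation}\label{eq:hstar}
\Delta(h_*)\,\partial\tau(h_*)\neq0\qquad\text{and}\qquad\tau(h_0)\tau(h_*)\notin K^p.
\end{equation}
One of $\tau(h_0)^2$, $\tau(h_0)\tau(h_*)$ and their sum lies outside $K^p$ and has degree at least $c\ell$. This proves (2).
\end{proof}

For (3) we need the linear version of Kneser's theorem.

\begin{thmD}[\cite{HLX}]
Let $K/E$ be a finite separable extension, and let $X,Y\subset K$ be nonzero $E$-subspaces. Write $XY$ for the span of the products, and let $E'$ be the field $\{a\in K:aXY\subset XY\}$. Then $\dim_EXY\geq\dim_EX+\dim_EY-\dim_EE'$.
\end{thmD}

\begin{lem}\label{lem:genus}
Let $B$ be thick and let $R_B\subset R$ be the ring generated by $\tau(\langle B\rangle)$. Then the image of $R_B$ in $R/f$ has codimension at most $C\ell$ over $\F_p$, for every nonzero ideal $f$.
\end{lem}

\begin{proof}
Let $V\subset R_B$ be the $\F_p$-span of $1$, $x$ and $\tau(B^C)$, for a suitably large $C$. Then $V\subset L(D)$, where $D$ is supported on $S$ and $\deg D\leq C\ell$. Also $\dim V\geq c_2\ell$ by~\eqref{eq:manytraces}.

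We first show that $V$ generates $K$. Let $K'$ be the field generated by $\tau(\langle B\rangle)$. The set $\tau(B^{r+1})$ lies in a Riemann--Roch space of $K'$ of degree at most $C\ell/[K:K']$. By~\eqref{eq:manytraces} the index $[K:K']$ is bounded independently of $c_1$, so $K'$ belongs to a fixed finite list. The same holds for every field containing $\tau(B^{r+1})$. For each proper subfield $K''$ in this list, Lemma~\ref{lem:subfields}(2) gives a $K''$-linear map $\lambda:K\to K''$ with $\lambda(1)=0$ such that $\lambda\circ\tau$ is a nonzero function on $\mathcal R_{K/K''}\G$. By Lemma~\ref{lem:escape} it does not vanish on $B^C$. Hence $V$ generates $K$.

Put $E=\F_p(x)$ and $e=[K:E]=\deg x$, and let $W$ be the $E$-span of $V$. We claim that $\dim_EW\geq c\ell$. The spaces $V_j=V\cap L(D-j(x)_\infty)$ vanish for $j>\deg D/e$, which is a bounded quantity. So $\dim V_j/V_{j+1}\geq c\ell$ for some $j$. Let $w_i\in V_j$ be independent modulo $V_{j+1}$. An $E$-linear relation among them can be written as $\sum a_i(1/x)w_i=0$, where the $a_i\in\F_p[T]$ do not all vanish at $0$. Comparing orders at the poles of $x$ gives $\sum a_i(0)w_i\in V_{j+1}$, which is impossible. This proves the claim.

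The extension $K/E$ is separable since $x\notin K^p$. Suppose $W^{j+1}\neq K$, and let $E'\neq K$ be its stabilizer. As $W$ contains $1$ and generates $K$, we have $\dim_E WE'\geq2\dim_EE'$. Theorem~D, applied to $W^j$ and $WE'$, gives
\[
\dim_EW^{j+1}\geq\dim_EW^j+\tfrac12\dim_EW.
\]
Since $e\leq C\ell$, we get $W^k=K$ for a bounded $k$.

Thus $R_B\cap L(kD)$ contains an $E$-basis of $K$. Multiplying it by $1,x,\ldots,x^{M-1}$ we obtain $Me$ elements of $R_B\cap L(kD+M(x)_\infty)$ which are independent over $\F_p$. The dimension of $L(kD+M(x)_\infty)$ is at most $Me+C\ell$, and this space maps onto $R/f$ when $M$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}(3)]
Let $\Sigma_1$ be the set of primes $P$ such that either $R_B\to R/P$ is not onto, or $P\cap R_B=P'\cap R_B$ for some $P'\neq P$. Group these primes according to their intersections with $R_B$. For each group $J$, the image of $R_B$ in $R/J$ has dimension at most $\frac12\deg J$. Hence $\deg\Sigma_1\leq C\ell$ by Lemma~\ref{lem:genus}. Let $\Sigma$ consist of $\Sigma_1$, the primes dividing $b\Delta(h_*)\partial\tau(h_*)$, and a fixed finite set that includes the primes which are not good. Put $\Lambda=\langle B\rangle$ and let $P\notin\Sigma$.

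By (1), the groups $\pi_P(\Lambda)$ and $G_P$ span the same algebra in $\varrho$. Theorem~B shows that the adjoint image of $\pi_P(\Lambda)$ lies between the group of points of a form over some field $\F_{q'}$ and its derived group. In particular $\tau$ takes its values on $\pi_P(\Lambda)$ in $\F_{q'}$. These values generate $R/P$, so $q'\geq|P|$. Thus $\pi_P(\Lambda)$ has bounded index in $G_P$. By (G-2) it equals $G_P$, provided the fixed finite set is large enough.

The element $\pi_P(h_*)$ is semisimple, so its order $j$ is prime to $p$. Suppose the class of $h_*^j$ in $\gb\otimes P/P^2$ vanishes. Then $\rho(h_*)^j\equiv1$ modulo $P^2$, so $\rho(h_*)\equiv\rho(h_*)^{p^a}$ for some $a\geq1$. Taking traces, $\tau(h_*)$ is a $p$-th power modulo $P^2$. This gives $\partial\tau(h_*)\in P$, contrary to the choice of $\Sigma$. So the class is nonzero. By (G-4) the conjugates of $h_*^j$ generate $\g\otimes P/P^2$, and hence $\pi_{P^2}(\Lambda)=\cG(R/P^2)$.

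The groups $\cG(R/P^2)$ are perfect, and each has a unique simple quotient $G_P/Z(G_P)$. A subgroup of a finite product of perfect groups which projects onto every pair of factors is the whole product. So it remains to consider two primes $P,P'\notin\Sigma$. If $\Lambda$ does not map onto the product, then by Goursat's lemma it maps into the graph of an isomorphism $G_P/Z(G_P)\to G_{P'}/Z(G_{P'})$. Such an isomorphism is the composition of a field automorphism and an isomorphism of algebraic groups \cite{St}. The reductions of $\tau|_\Lambda$ at $P$ and $P'$ then differ by a field isomorphism. Hence $P\cap R_B=P'\cap R_B$, a contradiction.
\end{proof}

\begin{cor}\label{cor:subgroups}
There is $c_3>0$ such that the following holds. Let $f$ be square-free, let $L\geq\deg f$, and let $\Gamma(f^2)\subset\Lambda\subset\Gamma$ be a subgroup. Then $\mu^L(\gamma\Lambda)\leq C[\Gamma:\Lambda]^{-c_3}$ for all $\gamma\in\Gamma$.
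\end{cor}

\begin{proof}
We may assume that $X=[\Gamma:\Lambda]$ is large. Put $\ell=2\lfloor c'\log_pX\rfloor$ for a small constant $c'$, so that $\ell\leq2L$. Suppose $\mu^L(\gamma\Lambda)>X^{-c_3}$, with $c_3$ small in terms of $c'$. By~\eqref{eq:shorten} the set $\Lambda\cap\Omega^\ell$ is thick. Proposition~\ref{prop:thick}(3) now gives $X\leq p^{C\ell}$, which is false if $c'$ is small.
\end{proof}

\section{Square-free part of Theorem~\ref{thm:main}}\label{sec:sqfree}

Call $H\subset\Gamma$ \emph{$(\eps,n)$-heavy} if $1\in H=H^{-1}$ and $\mu^L(H)\geq p^{-\eps n}$ for some $L\geq n$. From now on $n$ is assumed to be large in terms of all the other parameters. By~\eqref{eq:shorten} and the pigeonhole principle, a heavy set has the following properties.

\begin{enumerate}
\item[(H-1)] For $j\leq n$, the set $H_j:=H^2\cap\Omega^{2j}$ satisfies $\mu^{2j}(H_j)\geq p^{-2\eps n}$. In particular $H_{\lfloor\delta n\rfloor}$ is thick if $\eps$ is small in terms of $\delta$.
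\item[(H-2)] For every $f$, the set $H^2\cap\Gamma(f)$ is $(2\eps+C\deg f/n,\,n)$-heavy.
\end{enumerate}

The following is the main result of this section.

\begin{prop}\label{prop:sqfree}
For every $\eta>0$ there are $\eps>0$ and $k$ with the following property. Let $H$ be $(\eps,n)$-heavy and let $f$ be square-free with $\deg f\leq n$. Then there is a product of good primes $f'\mid f$, with $\deg(f/f')\leq\eta n$, such that
\begin{enumerate}
\item $\pi_{f'}(H^k)=\cG(R/f')$;
\item there are $z_1,\ldots,z_k\in H^k\cap\Gamma(f')$ such that, for each $P\mid f'$, some $z_i$ has nonzero class in $\gb\otimes P/P^2$.
\end{enumerate}
\end{prop}

In the next three lemmas $H$ is $(\eps,n)$-heavy, with $L$ as in the definition, and $J$ is a set of good primes.

\begin{lem}\label{lem:marginals}
There is a constant $k_1$ such that the following holds for every $\beta>0$, if $\eps$ is small in terms of $\beta$. If $\deg J\leq n$, then there is a probability measure $\omega$ on $H^{k_1}$ such that the total variation distances $t_P$ between $\pi_P(\omega)$ and the uniform measure on $G_P$ satisfy $\sum_{P\in J}t_P\deg P\leq\beta n$.
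\end{lem}

\begin{proof}
Let $\nu$ be $\mu^L$ conditioned on $H$, and put $\nu_P=\pi_P(\nu)$ and $\kappa=c_3/4$. Construct $E_P\subset G_P$ by repeatedly adding a coset of a proper subgroup whose part outside the set built so far has $\nu_P$-measure greater than $|P|^{-\kappa}$. The process stops after at most $|P|^\kappa$ steps. For $J'\subset J$, Corollary~\ref{cor:subgroups} and (G-2) give
\[
\nu\{h:\pi_P(h)\in E_P\text{ for all }P\in J'\}\leq Cp^{\eps n}\,p^{(\kappa-c_3/2)\deg J'}=Cp^{\eps n-\kappa\deg J'}.
\]
Sum this over the $p^{o(n)}$ sets $J'$ of degree at least $2\eps n/\kappa$. We find that
\[
\sum_{P\in J}\nu_P(E_P)\deg P\leq3\eps n/\kappa.
\]
Let $k$ be given by Lemma~\ref{lem:oneprime}, and put $\omega=\nu^{2k}$. If $\nu_P(E_P)\leq1/2$, that lemma applies to $\nu_P$ conditioned on the complement of $E_P$. So $t_P\leq2k\,\nu_P(E_P)+|P|^{-1}$ for all but finitely many $P$, and the lemma follows.
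\end{proof}

The next lemma uses random conjugates together with a character bound, a device we know from \cite{GLPS}.

\begin{lem}\label{lem:amplify}
There are constants $c_4>0$ and $k_2$ such that the following holds for every $\eta>0$, if $\eps$ is small in terms of $\eta$. Let $\eta n\leq\deg J\leq n$, and let $z\in\Gamma$ be noncentral in $G_P$ for all $P\in J$. Then there is $I\subset J$ with $\deg I\geq c_4\deg J$ such that the products of at most $k_2$ conjugates of $z$ by elements of $H^{k_2}$ cover $G_I$.
\end{lem}

\begin{proof}
The centralizer of $z$ in $G_J$ has index at least $p^{\deg J/2}$. By Corollary~\ref{cor:subgroups}, the set $\{\pi_J(hzh^{-1}):h\in H\}$ has at least $p^{c_3\deg J/3}$ elements. By Lemma~\ref{lem:regular} it has a regular subset $X$ with $\prod D_P\geq p^{c_3\deg J/4}$. Let $I_0$ be the set of $P\in J$ with $D_P\geq|P|^{c_3/8}$, from which we remove the primes of norm less than a large constant. Then $\deg I_0\geq c\deg J$.

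Let $P\in I_0$, let $u$ be the uniform measure on $G_P$, and let $\lambda,\lambda'$ be probability measures on $G_P$, with $\lambda'$ uniform on $D_P$ elements. For $g$ uniform in $G_P$, Plancherel's formula and Schur's lemma give
\[
\mathbb E\,\|\lambda*g\lambda'g^{-1}-u\|^2
=\frac1{|G_P|}\sum_{\sigma\neq1}\dim\sigma\,\|\sigma(\lambda)\|_{\rm HS}^2\,\frac{\|\sigma(\lambda')\|_{\rm HS}^2}{\dim\sigma}.
\]
The last factor is the average of $\chi_\sigma/\chi_\sigma(1)$ with respect to $\tilde\lambda'*\lambda'$. By (G-3) it is at most $C/D_P+C|P|^{-1/2}\leq|P|^{-c}$. Hence there is a constant $k$ with the following property. If $\lambda_1,\ldots,\lambda_k$ are each uniform on $D_P$ elements and $g_1,\ldots,g_k$ are independent and uniform, then $g_1\lambda_1g_1^{-1}*\cdots*g_k\lambda_kg_k^{-1}$ has expected squared norm at most $2/|G_P|$. By Jensen's inequality its expected Shannon entropy is at least $\log(|G_P|/2)$. If the $g_j$ have law $\pi_P(\omega)$ instead, with $\omega$ as in Lemma~\ref{lem:marginals}, the expected entropy is at least $(1-kt_P)\log(|G_P|/2)$.

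Now let $Z_1,\ldots,Z_k$ be independent and uniform in $X$. For $g_1,\ldots,g_k\in H^{k_1}$ let $Y$ be the projection of $\prod_jg_jZ_jg_j^{-1}$ to $G_{I_0}$. By the chain rule, the entropy of $Y$ is at least the sum over $P\in I_0$ of the entropy of $Y_P$ conditioned on the coordinates of all the $Z_j$ that precede $P$. Under this conditioning, the $P$-coordinate of each $Z_j$ is uniform on $D_P$ elements. Average over independent $g_j$ with law $\omega$. We find that for some choice of the $g_j$ the variable $Y$ takes at least $|G_{I_0}|p^{-C\beta n}$ values.

Choose a regular subset of these values by Lemma~\ref{lem:regular}(1), and let $I\subset I_0$ be the set in Lemma~\ref{lem:regular}(2). Then $\deg(I_0\setminus I)\leq C\beta n$, which is at most $\frac12\deg I_0$ if $\beta$ is small in terms of $\eta$. The lemma follows from Lemma~\ref{lem:regular}(2).
\end{proof}

Our last lemma produces elements of a congruence kernel. It uses the self-correction argument of \cite{BLR,BCLR}.

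\begin{lem}\label{lem:kernel}
Let $\eta>0$ and let $\eps$ be small in terms of $\eta$. Let $f_1$ be a product of good primes with $\pi_{f_1}(H^k)=\cG(R/f_1)$ for some $k\geq1$. Suppose that $\deg J\geq\eta n$, and that the least common multiple of $f_1$ and $J$ has degree at most $n$. For $P\in J$ let $\psi_P$ be the reduction of $\rho$ modulo $P^2$ if $P\mid f_1$, and modulo $P$ otherwise. Then there is $z\in H^{3k}\cap\Gamma(f_1)$ with
\[
\deg\{P\in J:\psi_P(z)\neq1\}\geq\tfrac1{14}\deg J.
\]
\end{lem}

\begin{proof}
Put $Q=\cG(R/f_1)$, choose a section $s:Q\to H^k$, and let $s_P=\psi_P\circ s$. Let $J_1$ be the set of $P\in J$ such that $s_P(yy')\neq s_P(y)s_P(y')$ for at least $1/7$ of the pairs $(y,y')$. If $\deg J_1\geq\frac12\deg J$, then $z=s(y)s(y')s(yy')^{-1}$ has the required property for some pair, by averaging. So assume that $J_2=J\setminus J_1$ has degree at least $\frac12\deg J$.

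Let $P\in J_2$ and $g\in Q$. For independent uniform $y,y'$, with probability greater than $5/7$ both $s_P(gy')^{-1}s_P(gy)$ and $s_P(y')^{-1}s_P(y)$ equal $s_P(y'^{-1}y)$. In that case $s_P(gy)s_P(y)^{-1}=s_P(gy')s_P(y')^{-1}$. So $s_P(gy)s_P(y)^{-1}$ takes one value $\phi_P(g)$ for more than $5/7$ of all $y$. Given $g,g'$, some $y$ realizes $\phi_P(gg')$ and $\phi_P(g')$ while $g'y$ realizes $\phi_P(g)$. Hence $\phi_P$ is a homomorphism.

For $J'\subset J_2$ consider the subgroup
\[
\Lambda_{J'}=\{\gamma\in\Gamma:\psi_P(\gamma)=\phi_P(\pi_{f_1}\gamma)\text{ for all }P\in J'\}.
\]
Its intersection with $\Gamma(f_1)$ is killed by each $\psi_P$ with $P\in J'$. So its index is at least $p^{\deg J'}$, by (G-1) and (G-4). By Corollary~\ref{cor:subgroups}, the union of the $\Lambda_{J'}$ with $\deg J'\geq\frac14\deg J$ has $\mu^L$-measure less than $p^{-\eps n}$. Choose $h\in H$ outside this union. Then $\psi_P(h)\neq\phi_P(\pi_{f_1}h)$ on a subset of $J_2$ of degree at least $\frac14\deg J$.

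The element $z=h\,s(y)\,s(\pi_{f_1}(h)y)^{-1}$ lies in $H^{3k}\cap\Gamma(f_1)$. For each $P\in J_2$ we have $\psi_P(z)=\psi_P(h)\phi_P(\pi_{f_1}h)^{-1}$ for more than $5/7$ of all $y$. Averaging over $y$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sqfree}]
We may remove from $f$ the primes which are not good. Suppose that $f_1\mid f$ and $\pi_{f_1}(H^k)=\cG(R/f_1)$; we start with $f_1=R$. If $J=f/f_1$ has degree greater than $\eta n/3$, then Lemma~\ref{lem:kernel} gives $z\in H^{3k}\cap\Gamma(f_1)$ which is noncentral on a subset of $J$ of degree at least $\frac1{14}\deg J$. By Lemma~\ref{lem:amplify}, the set $H^{Ck}\cap\Gamma(f_1)$ projects onto $G_I$ for some $I\subset J$ with $\deg I\geq c\eta n$. We may then replace $f_1$ by $f_1I$ and $k$ by $Ck$. After $O(1/\eta)$ steps we have $\deg(f/f_1)\leq\eta n/3$.

Now apply Lemma~\ref{lem:kernel} with $J=f_1$, remove from $J$ the primes with $\psi_P(z)\neq1$, and repeat until $\deg J\leq\eta n/3$. This takes a number of steps bounded in terms of $\eta$. If $z\in\Gamma(P)$ and $\rho(z)\not\equiv1$ modulo $P^2$, then $z$ has nonzero class in $\gb\otimes P/P^2$. So $f'=f_1/J$ has the required properties.
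\end{proof}

\section{Traces as multipliers}\label{sec:mult}

Let $A_k(H)\subset R$ be the set of sums of at most $k$ terms of the form $\pm\tau(\gamma_1)\cdots\tau(\gamma_{2j})$, with $0\leq j\leq k$ and $\gamma_i\in H^k$. Let $O_k(H)\subset\End_R(\g)$ be the set of sums of at most $k$ terms $\pm\Ad\gamma$ with $\gamma\in H^k$.

\begin{lem}\label{lem:digits}
For every $\delta>0$ there are $\eps>0$ and $k$ such that, if $H$ is $(\eps,n)$-heavy and $\deg f\leq n$, then the image of $A_k(H)$ in $R/f$ has density at least $p^{-\delta n}$.
\end{lem}

\begin{proof}
It is enough to obtain the bound $p^{-C\delta n}$, for small $\delta$. Let $k'$ be given by Proposition~\ref{prop:sqfree} for $\eta=\delta$. We will choose an integer $N$ large in terms of $\delta$, then $\delta'>0$ small in terms of $\delta,N,k'$, and finally $\eps$.

Put $\ell=2\lfloor\delta'n\rfloor$, and let $x$ be given by Proposition~\ref{prop:thick}(2) for the thick set $H_{\ell/2}$. Let $F\in\F_p[T]$ be irreducible of degree $N$, and put
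\[
y=F(x),\qquad n'=\deg y=N\deg x.
\]
If $N$ exceeds the degrees of the places in $S$, then $y$ has no zero in $S$. So the ideal $yR$ has degree $n'$.

Suppose $P^j\mid y$ with $j\geq1$. Then $P^{j-1}$ divides $\partial y=F'(x)\partial x$, and $F'(x)$ is a unit modulo $P$. Hence $P^{j-1}\mid\partial x$. Since $\partial x\neq0$ has degree at most $C\ell$, the radical of $yR$ has degree at least $n'-C\ell$. As $n'\geq cN\ell$, we can choose $N$ so that this is at least $(1-\delta)n'$. We choose $\delta'$ so that $k'n'\leq\delta n$.

By (H-1), the set $H_{n'}$ is $(2\eps n/n',n')$-heavy. For small $\eps$, Proposition~\ref{prop:sqfree} shows that $H_{n'}^{k'}$ maps onto $\cG(R/y')$, where $y'\mid y$ is a product of good primes with $\deg y'\geq(1-2\delta)n'$. By (G-4), the elements $\tau(\gamma)^2$ with $\gamma\in H_{n'}^{k'}$ include a set $\mathcal D$ of at least $p^{(1-3\delta)n'}$ elements which are distinct modulo $y$. Note that $\mathcal D\subset R_{Ck'n'}$.

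Put $M=\lceil2n/n'\rceil$, so that $2n\leq Mn'\leq3n$. The sums
\[
a_0+a_1y+\cdots+a_{M-1}y^{M-1},\qquad a_j\in\mathcal D,
\]
are pairwise distinct. They belong to $A_k(H)$ for some $k$ which depends only on $\delta$, because $N$ and $M$ are bounded in terms of $\delta$. They also lie in $L(D)$, where
\[
D=M(y)_\infty+Ck'n'\sum_{v\in S}v,\qquad2n\leq\deg D\leq Mn'+C\delta n.
\]
There are at least $p^{(1-3\delta)Mn'}$ of them, so their density in $L(D)$ is at least $p^{-C\delta n}$. Finally, $L(D)$ maps onto $R/f$.
\end{proof}

We view $\Hom_R(\gb,\g)$ as a submodule of $\End_R(\g)$.

\begin{prop}\label{prop:operators}
For every $\delta>0$ there are $\eps>0$ and $k$ such that, if $H$ is $(\eps,n)$-heavy and $\deg f\leq n$, then the image of $O_k(H)\cap\Hom_R(\gb,\g)$ in $\Hom_R(\gb,\g)\otimes R/f$ has density at least $p^{-\delta n}$.
\end{prop}

\begin{proof}
Again it is enough to obtain $p^{-C\delta n}$. Let $N=\dim\gb_K$, and consider the Capelli polynomial
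\[
\Phi(X;Y)=\sum_\sigma\operatorname{sgn}(\sigma)\,Y_0X_{\sigma(1)}Y_1\cdots X_{\sigma(N^2)}Y_{N^2}.
\]
It is multilinear, and substituting matrix units shows that it does not vanish on $\End(\gb_K)$. It is alternating in the $N^2$ variables $X_i$, and the linear map $X\mapsto aXa'$ has trace $\tr a\,\tr a'$. This gives Razmyslov's identity \cite[\S1.4]{Ro},
\begin{equation}\label{eq:razmyslov}
\tr a\,\tr a'\;\Phi(X;Y)=\sum_i\Phi(X_1,\ldots,aX_ia',\ldots,X_{N^2};Y).
\end{equation}

Apply Proposition~\ref{prop:thick}(1) to $H_{\lfloor\delta n\rfloor}$. The $\rho(h_i)$ span $\End(\gb_K)$. So we can substitute operators $\Ad h_i$ in $\Phi$ to obtain $T_0\in O_C(H)$ which induces a nonzero map on $\gb$. By repeated use of~\eqref{eq:razmyslov}, for every $k_3$ there is $k$ with the following property: for each $a\in A_{k_3}(H)$, some $T_a\in O_k(H)$ induces the same map on $\gb$ as $aT_0$. Put
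\[
T_{iji'}=(\Ad h_i-1)\Ad(h_j)\,T_0\Ad(h_{i'})\in\Hom_R(\gb,\g).
\]
The operator $T_a-aT_0$ takes values in $\z$, on which $\Gamma$ acts trivially. Replacing $T_0$ by $T_a$ in this formula therefore gives exactly $aT_{iji'}$. After enlarging $k$ we obtain
\[
\sum_{i,j,i'}A_{k_3}(H)\,T_{iji'}\subset O_k(H).
\]

The operators $\Ad(h_j)T_0\Ad(h_{i'})$ induce a spanning set of $\End(\gb_K)$. By~\eqref{eq:coinv} and Proposition~\ref{prop:thick}(1), the images of the $\Ad h_i-1$ span $\g_K$. So the $T_{iji'}$ span $\Hom_R(\gb,\g)\otimes K$. Their coordinates lie in $R_{C\delta n}$. Taking a determinant, we see that they generate an $R$-submodule of index at most $p^{C\delta n}$. The proposition now follows from Lemma~\ref{lem:digits}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Bounded generation}

\begin{prop}\label{prop:generation}
For every $\eta>0$ there are $\eps>0$ and $k$ such that, if $H$ is $(\eps,n)$-heavy and $\deg f\leq n$, then $|\pi_f(H^k)|\geq|f|^dp^{-\eta n}$.
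\end{prop}

We first need a lemma about commutators. For $g\in\Gamma$ let $a_P(g)$ be the supremum of the integers $a$ such that $[\gamma,g]\in\Gamma(P^a)$ for all $\gamma\in\Gamma$.

\begin{lem}\label{lem:secondcenter}
There is $0\neq b_0\in R$ with the following property. Let $h_i$ and $b$ be as in Proposition~\ref{prop:thick}(1), let $g\in\Gamma$, and suppose that $v_P(b_0b)<a=a_P(g)<\infty$. Then for some $i$ the class of $[h_i,g]$ in $\gb\otimes P^a/P^{2a}$ is not divisible by $P^{v_P(b_0b)+1}$.
\end{lem}

\begin{proof}
Regard the entries of $[\gamma,g]-1$, for $\gamma\in\Gamma$, as functions of $g$. They generate the ideal of the scheme theoretic center of $\G$ in $K[\G]$. The entries of $[\gamma',[\gamma,g]]-1$, for $\gamma,\gamma'\in\Gamma$, generate the same ideal, because the adjoint group has trivial scheme theoretic center. The functions in the first family span a finitely generated $R$-module. Hence there is $b_0\neq0$ which multiplies each of them into the ideal of $R[\cG]$ generated by the second family.

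So for some $\gamma,\gamma'$, an entry of $[\gamma',[\gamma,g]]-1$ has valuation at most $a+v_P(b_0)$. As a function of $\gamma$ this entry lies in $\cV_0$. By Proposition~\ref{prop:thick}(1), it has valuation at most $a+v_P(b_0b)$ at some $\gamma=h_i$. On the other hand, if the class of $[h_i,g]$ in $\gb\otimes P^a/P^{2a}$ is divisible by $P^j$ with $j\leq a$, then $[\gamma',[h_i,g]]\in\Gamma(P^{a+j})$, since $\Gamma$ acts trivially on $\z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
It is enough to prove the bound with $C\eta$ in place of $\eta$. Write $f=\prod P^{n_P}$, and define the \emph{weight} of a set of primes to be $\sum n_P\deg P$. We will several times discard from $f$ a set of primes of weight at most $\eta n$; this costs a factor of at most $p^{d\eta n}$.

\medskip
\emph{Step 1. Separating the exponents.}
Given an integer $N\geq1$, let $\eps_0$ be given by Proposition~\ref{prop:sqfree} for $\eta/N$. Choose $\theta\leq\eta$ small in terms of $\eps_0$, then $\theta_1<\theta$ small in terms of $\theta\eta$, and then an integer $N'>\max(N,1/\theta_1)$. The requirements on $\theta$ and $\theta_1$ appear below.

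Iterating the map $N\mapsto N'$ produces disjoint intervals $(N,N']$. For one of the first $\lceil1/\eta\rceil$ of them, the primes with $n_P\in(N,N']$ have weight at most $\eta n$. Fix this interval and discard these primes. Call $P$ \emph{low} if $n_P\leq N$, and \emph{high} if $n_P>N'$. All the parameters so far range over a finite set depending on $\eta$. We will choose $\delta$ small in terms of them, and $\eps$ last. Below, $k$ denotes an integer bounded in terms of $\eta$, which may increase from line to line.

\medskip
\emph{Step 2. The high primes.}
Put $f_1=\prod_{P\text{ high}}P^{\lceil\theta_1n_P\rceil}$, so that $\deg f_1\leq2\theta_1n$. By (H-2), there is $L\geq n$ such that $H^2\cap\Gamma(f_1)$ has $\mu^L$-measure at least $p^{-C\theta_1n}$.

Let $J$ be a set of high primes of weight at least $\eta n$. The elements $g$ with $a_P(g)\geq\theta n_P$ for all $P\in J$ form a subgroup $\Lambda_J$. Such an element commutes with $\Omega$ modulo an ideal of degree at least $\theta\eta n$. If its word length is at most $c\theta\eta n$, it therefore commutes with $\Omega$, and lies in the finite center of $\G(K)$. By~\eqref{eq:shorten} and~\eqref{eq:kesten} we get $\mu^L(\Lambda_J)\leq p^{-c\theta\eta n}$.

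If $\theta_1$ is small enough, some $g\in H^2\cap\Gamma(f_1)$ lies in none of the $p^{o(n)}$ groups $\Lambda_J$. After discarding a set of weight at most $\eta n$, we have
\[
\theta_1n_P\leq a_P(g)\leq\theta n_P\qquad\text{for all high }P.
\]
Put $\e_1=\prod_{P\text{ high}}P^{a_P(g)}$, so that $\deg\e_1\leq\theta n$. Let $h_i$ and $b$ be given by Proposition~\ref{prop:thick}(1) for $H_{\lfloor\delta n\rfloor}$, and put $w_i=[h_i,g]\in H^C\cap\Gamma(\e_1)$.

\medskip
\emph{Step 3. The low primes.}
By (H-2), the set $H'=H^2\cap\Gamma(\e_1^2)$ is $(\eps_0,n)$-heavy if $\theta$ is small enough. Apply Proposition~\ref{prop:sqfree} to $H'$ and the product of the low primes. After discarding a set of weight at most $\eta n$, the product $\e_0$ of the low primes satisfies
\begin{equation}\label{eq:onto}
\pi_{\e_0}(H'^k)=\cG(R/\e_0).
\end{equation}
We also obtain elements $z_i\in H^k\cap\Gamma(\e_0\e_1^2)$ as in part (2) of that proposition. By~\eqref{eq:onto} we can multiply each $w_i$ by an element of $H'^k$ so that it lies in $\Gamma(\e_0)$. This does not change $w_i$ modulo $\e_1^2$.

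Put $\e=\e_0\e_1$. Then $\e\mid f$ and $f\mid\e^{N'}$, and all the $z_i$ and $w_i$ lie in $H^k\cap\Gamma(\e)$. Their number $s$ is bounded independently of $\delta$.

\medskip
\emph{Step 4. Filling the congruence filtration.}
For $j\geq1$ put $M_j=\g\otimes\e^j/\e^{j+1}$. Define the \emph{content} of a family $\xi_i\in M_j$ to be the largest divisor $\fc$ of $\e$ that divides the images of all the $\xi_i$ in $\gb\otimes\e^j/\e^{j+1}$. Then
\[
\sum_i\Hom_R(\gb,\g)\,\xi_i=\fc M_j.
\]
If $\xi$ is the class of $z$, then $\sum\pm\Ad(\gamma)\xi$ is the class of $\prod\gamma z^{\pm1}\gamma^{-1}$. Proposition~\ref{prop:operators} therefore has the following consequence.

\begin{itemize}
\item[($*$)] If $s'$ elements of $H^k\cap\Gamma(\e^j)$ have classes of content $\fc$, then after enlarging $k$, the classes of the elements of $H^k\cap\Gamma(\e^j)$ have density at least $p^{-s'\delta n}|\fc|^{-d}$ in $M_j$.
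\end{itemize}

By Step~3 and Lemma~\ref{lem:secondcenter}, the content of the classes of the $z_i$ and $w_i$ divides $b_0b$. By ($*$), the classes of $H^k\cap\Gamma(\e)$ form a set $Y_1\subset M_1$ of density at least $p^{-\delta_1n}$, where $\delta_1=(s+C)\delta$.

Suppose that the classes of $H^k\cap\Gamma(\e^j)$ form a set $Y_j\subset M_j$ of density at least $p^{-\delta_jn}$, where $\delta_j\geq\delta_1$. The elements of $M_j$ whose content is divisible by a given $\fc$ have density at most $|\fc|^{-1}$, and $\e$ has $p^{o(n)}$ divisors. So some $\xi\in Y_j$ has content $\fc$ with $\deg\fc\leq2\delta_jn$.

The map $\gb\to\Hom_R(\g,\gb)$ given by the bracket is injective, by \S\ref{sec:lie}. It thus has a left inverse up to a fixed nonzero scalar. It follows that for $\fc'\mid\e$, the elements $\xi'\in M_1$ such that $\fc'$ divides the content of $[\xi,\xi']\in M_{j+1}$ have density at most $C|\fc|/|\fc'|$. Summing over $\fc'$, we find $\xi'\in Y_1$ such that the content of $[\xi,\xi']$ has degree at most $4\delta_jn$. This bracket is the class of a commutator in $H^{4k}\cap\Gamma(\e^{j+1})$. By ($*$) we obtain $Y_{j+1}\subset M_{j+1}$, with $\delta_{j+1}=(4d+1)\delta_j$.

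Choose $\delta$ so small that $\sum_{j<N'}\delta_j\leq\eta$. The module $M_j$ maps onto $\g\otimes(\e^j+f)/(\e^{j+1}+f)$, and the image of $Y_j$ has density at least $p^{-\delta_jn}$. For $1\leq j<N'$, the orders of these quotients have product $(|f|/|\e|)^d$. Multiply representatives of the elements of $\cG(R/\e_0)$, taken from~\eqref{eq:onto}, by representatives of these images, in increasing order of $j$. The products are distinct modulo $f$. Hence
\[
|\pi_f(H^k)|\geq|\cG(R/\e_0)|\,\Bigl(\frac{|f|}{|\e|}\Bigr)^dp^{-\eta n}\geq|f|^d|\e_1|^{-d}p^{-2\eta n}\geq|f|^dp^{-C\eta n}.\qedhere
\]
\end{proof}

\subsection{Dimensions of representations}

\begin{lem}\label{lem:dimension}
There is $c_5>0$ with the following property. Let $\sigma$ be an irreducible complex representation of $\overline\Gamma$ which factors through $\pi_f$, but not through $\pi_{f'}$ for any proper divisor $f'$ of $f$. Then $\dim\sigma\geq c|f|^{c_5}$.
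\end{lem}

\begin{proof}
Let $U_j$ be the $j$-th congruence subgroup of $\cG(R_P)$, and let $j=v_P(f)\geq1$. Suppose that $P$ is good or that $j$ is large. Then $U_{j-1}\subset\overline\Gamma$, and $\sigma$ is trivial on $U_j$ but not on $U_{j-1}$.

Assume first that $j\geq4$, and put $i=\lfloor j/2\rfloor$. The restriction of $\sigma$ to $U_{j-i}/U_j\cong\g/P^i\g$ contains a character $\chi$ which is nontrivial on $P^{i-1}\g$. The group $U_{\lceil i/2\rceil}$ lies in $\overline\Gamma$, and conjugation by it multiplies $\chi$ by the characters $\chi([\xi,\cdot\,])$ with $\xi\in P^{\lceil i/2\rceil}\g$. The elements $\xi\in\g$ for which this character is trivial form an $R$-submodule $\mathfrak n$.

Let $e_P$ be the least integer with $P^{e_P}\g\subset[\g,\g]$ locally at $P$; it is zero if $P$ is good. If $P^a\g\subset\mathfrak n$, then $\chi$ is trivial on $P^{a+e_P}\g$, and so $a\geq i-e_P$. Hence $\chi$ has at least $|P|^{\lfloor j/4\rfloor-e_P}$ conjugates.

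Now let $P$ be good and $j\leq3$. If $j=1$ we use (G-2). If $j=2$ or $3$, then $\sigma$ contains a nontrivial character of $U_{j-1}/U_j\cong\g/P\g$. It is not fixed by $G_P$, by (G-4), so it has at least $|P|^{1/2}$ conjugates.

By (G-1), $\sigma$ is a tensor product of representations of the good factors and of one further factor, which involves a fixed finite set of primes. For each good factor we have obtained the lower bound $|P|^{j/8}$. For the remaining factor we use the prime at which $|P|^j$ is largest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:SA} we may work under the standing assumption. Let $\sigma$ be a nontrivial irreducible representation of $\overline\Gamma$, let $f$ be as in Lemma~\ref{lem:dimension}, and let $\lambda$ be an eigenvalue of $\sigma(\mu)$. We must bound $\lambda$ away from $1$. Only finitely many $\sigma$ have $\deg f$ below a given bound, and for each of them $\lambda<1$. So we may assume that $n=\deg f$ is large.

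Put $\eta=c_5/6$, and let $\eps$ and $k$ be given by Proposition~\ref{prop:generation}. Let $\Theta=p^{\delta n}$, where $\delta$ is small in terms of $\eps$, $k$ and $\eta$. Consider the measures $\nu_j=\pi_f(\mu^{2^jn})$. Their norms lie between $p^{-Cn}$ and $1$. So $\|\nu_j*\nu_j\|\geq\Theta^{-1}\|\nu_j\|$ for some $j\leq C/\delta$.

Let $A$ be given by Theorem~C.1 for $\nu_j$. Its preimage in $\Gamma$ is $(C\delta,n)$-heavy. By Proposition~\ref{prop:generation},
\[
|f|^{d-\eta}\leq|A^k|\leq\Theta^{Ck}\|\nu_j\|^{-2}\leq|f|^\eta\|\nu_j\|^{-2}.
\]
The eigenvalue $\lambda$ has multiplicity at least $\dim\sigma$ in $\ell^2(\pi_f(\Gamma))$. Computing the trace of $\nu_j*\nu_j$ on this space, we get
\[
\lambda^{2^{j+1}n}\dim\sigma\leq|\pi_f(\Gamma)|\,\|\nu_j\|^2\leq|f|^{3\eta}.
\]
By Lemma~\ref{lem:dimension} this gives $\lambda^{2^{j+1}n}\leq p^{-c_5n/3}$. Since $j$ is bounded, $\lambda$ is bounded away from $1$.
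\end{proof}

\end{document}
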